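\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}\newcommand{\cpt}{\mathbf K}
\newcommand{\OO}{\mathcal O}\newcommand{\EE}{\mathcal E}\newcommand{\RR}{\mathcal R}
\newcommand{\aaa}{\mathfrak a}\newcommand{\zzz}{\mathfrak z}\newcommand{\nnn}{\mathfrak n}
\newcommand{\ccc}{\mathfrak c}\newcommand{\eps}{\varepsilon}\newcommand{\One}{\mathbf 1}
\newcommand{\pl}{\mu_{\rm pl}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\kr}{kr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
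\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A uniform Weyl law for Hecke operators]{Weyl's law for Hecke operators on ${\rm GL}(n)$,\\ uniformly in the number field and the level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Weyl's law for Hecke operators on spherical cusp forms of ${\rm GL}(n)$ with an error term that is uniform in the number field, the level and the Hecke operator. Only $n$ and the signature are fixed. For smooth weights and $n\ge3$ we determine the best possible saving in the spectral parameter and in the discriminant $D$. As $D\to\infty$, the asymptotic formula in level one persists for Hecke operators of degree up to $D^{n^2-1-\eps}$.
\end{abstract}
\maketitle

\section{Introduction}
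Weyl's law says that the spectral parameters of cusp forms are distributed according to the Plancherel measure, cf.\ \cite{DKV79,Mu07,LiVe07,LaMu09}. Matz \cite{Ma17} weighted the count by the trace of a Hecke operator $\tau$. For $\GL_n$ over a fixed imaginary quadratic field she bounded the error by $t^{d-1}(\log t)^{n+1}$ times unspecified powers of the level and of the degree of $\tau$, the main term being of order $t^d$. Matz and Templier \cite{MaTe21} treated $\GL_n$ over $\Q$. Finis and Matz \cite{FiMa21} obtained the error $\|\tau\|_1t^{d-1}$, in fixed level, for split classical groups over $\Q$ not of type $A_1$ or $A_2$. See \cite{FiLa21,Ei22} for further groups, and \cite{BrMi24} for a count by analytic conductor.

In all these works the ground field is fixed. For varying fields there are limit multiplicity and density theorems for $\SL_2$ and its inner forms \cite{Ma19,FHMM}, and Benjamini--Schramm convergence is known in general, without a rate \cite{FHR}. Chaudouard \cite{Ch26} has recently computed the global coefficients of the trace formula for $\GL_n$.

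The aim of this paper is a Weyl law in which the spectral parameter, the Hecke operator, the level and the field all vary, with a saving whenever the spectral parameter, the level or the discriminant is large.

\subsection*{Setup}
Fix $n\ge2$ and an algebra $F_\infty=\R^{r_1}\times\C^{r_2}$ of dimension $n_F$. We assume $n_F(n-1)\ge2$. This excludes only $\GL_2$ over $\Q$, whose Weyl law has a term of size $t\log t$. Let $F$ be any number field with $F\otimes\R\simeq F_\infty$, with integers $\OO$, adeles $\A$, class number $h_F$ and absolute discriminant $D$. Let $G=\GL_n$, with centre $Z$ and standard maximal compact subgroup $\cpt=\cpt_\infty\cpt_f$. We write $d$, $\aaa$ and $W$ for the dimension, the Cartan subspace and the Weyl group of the symmetric space of $\PGL_n(F_\infty)$, and $\pl$ for the spherical Plancherel measure on $i\aaa^*$.

For an open subgroup $K\subseteq\cpt_f$ let $\mathcal F_K$ be the family of cuspidal representations $\pi$ of $G(\A)$ which are trivial on $Z(F_\infty)$ and have a non-zero $\cpt_\infty K$-fixed vector. Let $\lambda_\pi\in\aaa^*_\C/W$ be the parameter of $\pi_\infty$. The units $\OO^\times\subseteq Z(\A_f)$ act trivially on such $\pi$, so we may and do assume $\OO^\times\subseteq K$. Put
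\[
N=[\SL_n(\hat\OO):K\cap\SL_n(\hat\OO)],\qquad
V=\vol\big(G(F)Z(F_\infty)\backslash G(\A)/K\big)\asymp h_FD^{(n^2-1)/2}[\cpt_f:K],
\]
where the volume is taken with respect to the Haar measure of $\PGL_n(F_\infty)$.

For $g\in G(\A_f)$ let $\tau=\vol(K)^{-1}\One_{KgK}$, and $\deg\tau=|KgK/K|=\|\tau\|_1$. Put $z(\tau)=1$ if $g\in Z(F)K$, and $z(\tau)=0$ otherwise. For a $W$-invariant function $h$ on $\aaa^*_\C$ the error in Weyl's law is
\[
\EE(h,\tau)=\sum_{\pi\in\mathcal F_K}h(\lambda_\pi)\tr\pi_f(\tau)-z(\tau)V\int_{i\aaa^*}h\,d\pl .
\]
Implied constants may depend on $n$ and $F_\infty$, but never on $F$, $K$, $\tau$ or $t$.

\subsection*{Results}
Let $\Omega\subseteq i\aaa^*$ be a $W$-invariant bounded domain with piecewise $C^2$-boundary, and let $0<\eps\le1/2$.

\begin{theorem}\label{thm:main}
There is $\delta>0$, depending only on $n$ and $F_\infty$, such that for all $F$, $K$, $\tau$ and $t\ge1$,
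\[
\EE(\One_{t\Omega},\tau)\ll_{\Omega,\eps}Vt^{d-1}\bigg(\frac{(\deg\tau)^{1/2}}{\log(2tDN)}+\frac{(\deg\tau)^{1+\eps}}{(tDN^\eps)^{\delta}}\bigg).
\]
\end{theorem}

For smooth weights we find the exact exponent of the error in $t$ and $D$. Let $h$ be a $W$-invariant Paley--Wiener function and $h_t(\lambda)=h(\lambda/t)$.

\begin{theorem}\label{thm:smooth}
{\rm(i)} With $\delta$ as above, for all $F$, $K$, $\tau$ and $t\ge1$,
\[
\EE(h_t,\tau)\ll_{h,\eps}Vt^d\,(t^{n_F}D)^{-(n-1)+\eps}\,N^{-\delta\eps}(\deg\tau)^{1+\eps}.
\]
{\rm(ii)} Suppose that $n\ge3$, $h\neq0$, and $h\ge0$ on $i\aaa^*$. Whenever $tD$ is sufficiently large, there are $K$ of index $O_h(1)$ and $\tau$ of degree one with
\[
|\EE(h_t,\tau)|\gg_{h,\eps}Vt^d\,(t^{n_F}D)^{-(n-1)}D^{-\eps}.
\]
\end{theorem}

\begin{rem}
(i) For an arbitrary compact bi-$K$-invariant set, as in \cite[Theorem 1.1]{Ma17}, summing over double cosets gives the error $V(\deg\tau)^{1+\eps}t^{d-1}/\log(2tDN)$. Thus the field and the level cost no more than the factor $V$ of the main term. The logarithmic saving is the analogue of B\'erard's \cite{Be77} for compact manifolds.

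(ii) We do not claim that the logarithm in Theorem~\ref{thm:main} or the exponent of $N$ is optimal, and we treat only the trivial $\cpt_\infty$-type. The constants are ineffective, since we use the Brauer--Siegel theorem.
\end{rem}

\subsection*{Unramified Hecke operators}
For these the $\eps$ can be removed, which sharpens the bound of \cite{FiMa21} for $\GL_n$.

\begin{cor}\label{cor:unr}
If $g_v=1$ for all $v$ with $\cpt_v\not\subseteq K$, then $\EE(\One_{t\Omega},\tau)\ll_\Omega V\deg\tau\cdot t^{d-1}/\log(2tDN)$.
\end{cor}

A tempered eigenvalue of $\tau$ has size about $(\deg\tau)^{1/2}$. One therefore wants to know for which degrees the error is small compared with $V(\deg\tau)^{1/2}$.

\begin{theorem}\label{thm:range}
Let $K=\cpt_f$. There is $\delta'>0$, depending only on $n$ and $\eps$, such that
\[
\EE(h,\tau)\ll_{h,\eps}V(\deg\tau)^{1/2}D^{-\delta'}\qquad\text{whenever }\deg\tau\le D^{n^2-1-\eps}.
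\]
\end{theorem}

This is the whole range in which the one-dimensional representations can be neglected. If $\det g$ generates a principal ideal they contribute $h_Fh(\rho)\deg\tau$, which reaches $V(\deg\tau)^{1/2}$ at $\deg\tau\asymp D^{n^2-1}$.

\begin{cor}\label{cor:coeff}
Let $K=\cpt_f$ and $L(s,\pi)=\sum a_\pi(\mathfrak b)\mathbb N(\mathfrak b)^{-s}$. Put $\delta_n(\mathfrak b)=1$ if $\mathfrak b$ is the $n$th power of a principal ideal, and $\delta_n(\mathfrak b)=0$ otherwise. Then, for some $\delta'=\delta'(n,\eps)>0$,
\begin{align*}
\frac1V\sum_{\pi\in\mathcal F_K} h(\lambda_\pi)a_\pi(\mathfrak b)&=\frac{\delta_n(\mathfrak b)}{\mathbb N(\mathfrak b)^{(n-1)/2}}\int h\,d\pl+O_{h,\eps}(D^{-\delta'})&&\text{if }\mathbb N(\mathfrak b)\le D^{n+1-\eps},\\
\frac1V\sum_{\pi\in\mathcal F_K} h(\lambda_\pi)\frac{|\tr\pi_f(\tau)|^2}{\deg\tau}&=\int h\,d\pl+O_{h,\eps}(D^{-\delta'})&&\text{if }\deg\tau\le D^{(n^2-1)/2-\eps}.
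\end{align*}
\end{cor}

The first range exceeds the conductor $D^n$ of the $L$-functions. The second formula is an asymptotic form of the density hypothesis at the finite places as the field varies, cf.\ \cite{FHMM}.

\subsection*{Outline of the proof}
We use Arthur's trace formula, but not its fine geometric expansion. The reduction theory of Stuhler and Grayson \cite{Gr84}, used for the trace formula in \cite{Ch16}, is uniform in $F$. It reduces the geometric side to an integral of the kernel over a compact set.

We bound this integral for each conjugacy class by counting successive cyclic vectors. For regular classes this is the unfolding of Jacquet and Zagier \cite{JaZa87}, which leads to zeta functions of orders, cf.\ \cite{Yu13}. The main observation is that one can then multiply by rank one perturbations of the identity. This replaces the orbit by the set of all Hessenberg matrices, over which the integral is a Satake transform. It gives a bound of Harish-Chandra's type for every class, with the correct powers of $D$ and $t$.

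On the spectral side we follow \cite{LaMu09,FLM15}, keeping track of $F$.

\subsection*{Organisation of the paper}
Sections \ref{sec:not}--\ref{sec:sph} are preparatory. The geometric side is treated in Sections \ref{sec:loc}--\ref{sec:geom}, and the spectral side in Section~\ref{sec:spec}. The results are proved in Sections \ref{sec:main}--\ref{sec:range}.

\section{Notation}\label{sec:not}
The letters $c$ and $C$ denote small and large positive constants depending only on $n$ and $F_\infty$, and $\eta>0$ is arbitrarily small. They may change from line to line. From now on implied constants may also depend on $\eps$, $\eta$, and the fixed $\Omega$ or $h$. Since at most $n_F$ places lie over a prime, $A^{|S|}\ll_A(\prod_{v\in S}q_v)^\eta$ for every $A>0$ and every finite set $S$ of finite places. We use this without comment.

\subsection{Measures}
We fix Haar measures at the archimedean places. At the finite places we give volume one to the integral points of $\GL_m$ and of its standard Levi subgroups and unipotent radicals. On a unipotent radical $U(\A)$ this is $\asymp D^{\dim U/2}$ times the Tamagawa measure. Let $X=G(F)\backslash G(\A)^1$, and let $\kappa_F$ be the residue of $\zeta_F$ at $1$. By Siegel's volume formula and the Brauer--Siegel theorem,
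\begin{equation}\label{eq:vol}
v_n:=\vol(X)\asymp\kappa_FD^{n^2/2},\qquad D^{-\eta}\ll\kappa_F\ll D^\eta .
\end{equation}
We identify $G(\A)^1$ with $A_G\backslash G(\A)$, where $A_G\simeq\R_{>0}$. Let $\zzz$ be the quotient of $\R^{r_1+r_2}$ by the diagonal. For $x\in G(F_\infty)$ put $\Log x=(\frac1n\log|\det x_v|)_v\in\zzz$, with the ordinary absolute value. Let $\RR$ be the covolume of the lattice $\Lambda=\Log Z(\OO)$, and $w_F$ the number of roots of unity. With compatible archimedean measures, $V=w_Fv_n/(\RR\vol K)$.

\subsection{Hermitian bundles}
Let $\|\cdot\|_v$ be the standard norm on $F_v^n$, normalised like $|\cdot|_v$, or the associated operator norm. For $x\in G(\A)$ let $\mathcal V_x$ be $F^n$ with the norms $\|x_v^{-1}\,\cdot\,\|_v$. Every subquotient $E$ inherits norms and has an Arakelov degree, with $\deg\mathcal V_x=\log|\det x|$. Let $\mu_{\max}(E)$ be the largest slope $\deg/\dim$ of a subspace, and $\mu_{\min}(E)$ the smallest slope of a quotient. The vectors of norm at most $1$ at all finite places form the \emph{lattice} of $E$. We use the following standard facts, cf.\ \cite{Gr84,Bo96}.
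\begin{itemize}
\item[(B1)] For subspaces, $\deg(E+E')+\deg(E\cap E')\ge\deg E+\deg E'$. Only finitely many subspaces have degree above a given bound.
\item[(B2)] A non-zero linear map $A:E\to E'$ has $\prod_v\|A\|_v\ge e^{\mu_{\min}(E)-\mu_{\max}(E')}$. By the pigeonhole principle, the number of $A$ with $\|A\|_v\le r_v$ for all $v$ is therefore
\[\ll\Big(1+e^{\mu_{\max}(E')-\mu_{\min}(E)}\prod_v r_v\Big)^{\dim\Hom(E,E')}.\]
In particular, there are $\ll\prod r_v$ elements $a\in F^\times$ with $|a|_v\le r_v$ for all $v$.
\item[(B3)] The lattice of $E$ has covolume $\asymp D^{\dim E/2}e^{-\deg E}$, and is generated by vectors of length $\ll(De^{-\mu_{\min}(E)})^{1/n_F}$. The latter is the transference theorem, combined with (B2) for the dual lattice.
\end{itemize}

\section{Hecke algebras and congruence subgroups}\label{sec:hecke}
\subsection{Degrees}
If $x\in\GL_m(F_v)$ has elementary divisors $a_i$ with $|a_1|\ge\dots\ge|a_m|$, put
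\[
\Delta(x)=\prod_{i<j}|a_i/a_j|=\prod_{j=1}^{m-1}\big(\|{\wedge^j}x\|\,|\det x|^{-j/m}\big)^2 .
\]
Write $x\in\cpt_vp(x)$ with $p(x)$ in the Borel subgroup $P_0$, and let $\delta_0$ be the modulus of $P_0$. Then $\delta_0(p(x))\le\Delta(x)$. Harish-Chandra's function is $\Xi(x)=\int_{\cpt_v}\delta_0(p(xk))^{-1/2}dk$. We extend $\Delta$ and $\Xi$ to $\A_f$ as products. Macdonald's formulas \cite{Mac71} give
\begin{equation}\label{eq:mac}
\Delta(g)\le|\cpt_fg\cpt_f/\cpt_f|\ll\Delta(g)^{1+\eta},\qquad\Delta(g)^{-1/2}\le\Xi(g)\ll\Delta(g)^{-1/2+\eta}.
\end{equation}
Since $\SL_n(\hat\OO)$ is transitive on $\cpt_fg\cpt_f/\cpt_f$, we also have $\Delta(g)\le N\deg\tau$.

For a polynomial $\chi$ define $\Delta(\chi)$ by the first formula above, using its roots at each finite place. Let $\chi$ be the characteristic polynomial of $x\in KgK$. Then $\Delta(\chi)=\lim\Delta(x^j)^{1/j}$, while $\Delta(x^j)\le\Delta(g)^j$ and $\Delta(x^j)\le N(\deg\tau)^j$. Hence
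\begin{equation}\label{eq:scale}
\Delta(\chi)\le\min\{\Delta(g),\deg\tau\}.
\end{equation}

\subsection{The level}
Let $\nnn_0\le N^{n^2}$ be the product of the indices of $K$ in the root subgroups of $\SL_n(\hat\OO)$. Then $K$ contains all elementary matrices congruent to $1$ modulo $\nnn_0$. By Gaussian elimination it contains the principal congruence subgroup $\Gamma(\nnn)\subseteq\SL_n(\hat\OO)$ of level $\nnn=\nnn_0^2$. Let $S$ be the set of places dividing $\nnn$. We measure how close $x\in\GL_m(\A_f)$ is to a scalar by
\[
\omega_v(x)=\|x_v\|\big/\min_{z\in F_v}\|x_v-z\|,\qquad\omega(x)=\prod_{v\in S}\omega_v(x)\ge1 .
\]
For a fixed field, estimates like the following are due to Finis and Lapid \cite{FiLa18}, see also \cite{ABB17}. We give a proof which is uniform in $F$.

\begin{lemma}\label{lem:fix}
For $x,g'\in G(\A_f)$ we have $\vol\{k\in\cpt_f:k^{-1}xk\in g'K\}\ll(\Delta(x)\omega(x))^CN^{-c}$.
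\end{lemma}
\begin{proof}
Call this volume $\beta$, assume $\omega(x)<\infty$, and put $r=n^2-1$. Choose $k_i,k_i',l_i\in\cpt_f$ and $a_i\in\hat\OO$ independently at random for $1\le i\le r$, and put
\[
k_i''=k_i'\,l_i(1+a_iE_{12})l_i^{-1},\qquad\Psi=\prod_{i=1}^r(k_i^{-1}xk_i)^{-1}\big((k_i'')^{-1}xk_i''\big)\in\SL_n(\A_f).
\]
Then $\Psi\in K$ with probability at least $\beta^{2r}$. Let $\mathcal J$ be the Jacobian of $a\mapsto\Psi$ with respect to the invariant volume form of $\SL_n$ over $\Z$, and $|\mathcal J|=\prod_{v\in S}|\mathcal J|_v$. At each place this map is polynomial of bounded degree, so its fibres contain $O(1)$ points with $\mathcal J\ne0$. The image of $K\cap\SL_n(\hat\OO)$ in $\SL_n(F_S)$ has measure at most $1/N$. Hence the probability that $\Psi\in K$ and $|\mathcal J|\ge N^{-1/2}$ is at most $C^{|S|}N^{-1/2}$. By Markov's inequality it remains to show that $|\mathcal J|_v^{-c}$ has mean $\ll(\Delta(x_v)\omega_v(x))^C$.

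Absorbing $a_i$ into $k_i'$, we may take $a=0$. We may also assume $\|x_v\|=1$, so that $|\det x_v|\ge\Delta(x_v)^{-1}$. After clearing determinants, $\mathcal J$ is a polynomial over $\Z$ in $x,k,k',l$ which depends only on $n$.

For non-scalar $x\in\GL_n(\C)$ it is not identically zero in $k,k',l$. Indeed, for $k=k'$ the $i$th partial derivative of $\Psi$ is $(1-{\rm Ad}(k_i^{-1}x^{-1}k_i)){\rm Ad}(l_i)E_{12}$. Such vectors form a non-zero conjugation invariant set, and so span $\mathfrak{sl}_n$. Apply the Nullstellensatz to the coefficients of $\mathcal J$ as a polynomial in $k,k',l$, and to the functions $x_{ij}\det x$ and $(x_{ii}-x_{jj})\det x$ for $i\ne j$. It shows that the largest coefficient has absolute value $\gg(\Delta(x_v)\omega_v(x))^{-C}$.

Finally, a polynomial $P$ of bounded degree in $j=O(1)$ variables, with largest coefficient of size $\|P\|$, satisfies $\int_{\OO_v^j}|P|^{-c}\ll\|P\|^{-c}$. For $j=1$, factor $P$ and use H\"older's inequality with $\int_{\OO_v}|y-\alpha|^{-1/2}dy\ll\max(1,|\alpha|)^{-1/2}$. The general case follows by induction on $j$.
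\end{proof}

We record two consequences. Let $\bar\tau(x)=\int_{\cpt_f}\tau(k^{-1}xk)\,dk$, and let $\tau_0$ be the characteristic function of $\cpt_fg\cpt_f$ divided by its volume. Writing $KgK$ as a union of cosets $g'K\subseteq g'\cpt_f$ gives $\bar\tau\le\vol(K)^{-1}\deg\tau\cdot\tau_0$. If $x$ is block upper triangular with first block $x_1$ of size at least $2$, then $\omega(x)\le\Delta(x)\omega(x_1)$. A weighted geometric mean with Lemma~\ref{lem:fix} therefore yields, for such $x$,
\begin{equation}\label{eq:taubar}
\bar\tau(x)\ll\vol(K)^{-1}\deg\tau\cdot\Delta(g)^{\eps/2}N^{-c\eps}\,\omega(x_1)^{1/2}\tau_0(x).
\end{equation}
Next let $U\ne1$ be a standard unipotent radical. For $u\in U(\hat\OO)$ and $g'=1$ the volume in Lemma~\ref{lem:fix} is at most $1$, hence also $\ll\omega(u)^{1/2}N^{-c}$. As $\omega_v(u)\le|u_{1n}|_v^{-1}$, Burnside's lemma gives
\begin{equation}\label{eq:cusps}
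|U(\hat\OO)\backslash\cpt_f/K|\ll\vol(K)^{-1}N^{-c}.
\end{equation}

\section{Spherical functions and test functions}\label{sec:sph}
For $x$ in $\GL_m(F_\infty)$, or in one of its factors, let $\ell(x)$ be the distance by which $x$ moves the base point of the symmetric space of $\PGL_m$. For bounded $x$ the next lemma holds with $\theta=1/2$ by \cite{BlPo16,MaTe21}. We need a version for all $x$.

\begin{lemma}\label{lem:sph}
There is $0<\theta\le1/2$ such that the tempered spherical functions of $\PGL_n(\R)$ and $\PGL_n(\C)$ satisfy $\phi_\lambda(x)\ll e^{C\ell(x)}(1+\|\lambda\|\ell(x))^{-\theta}$.
\end{lemma}
\begin{proof}
For $n=2$, Mehler's integral and the formula $\sin(\nu r)/(\nu\sinh r)$ give this with $\theta=1/2$ and $C=0$. In general take $x={\rm diag}(a_1\ge\dots\ge a_n>0)$ of determinant one, and choose $j$ with $|\lambda_j-\lambda_{j+1}|\gg\|\lambda\|$. In Harish-Chandra's integral over ${\rm SO}(n)$ or ${\rm SU}(n)$, integrate first over the copy of ${\rm SO}(2)$ or ${\rm SU}(2)$ in the positions $j,j+1$. The rank one case gives
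\[
\phi_\lambda(x)\ll e^{C\ell(x)}\int\big(1+\|\lambda\|\,\ell(p_j(xk))\big)^{-1/2}dk,
\]
where $p_j$ is the corresponding $2\times2$ block of the upper triangular Iwasawa factor $p(xk)$.

Let $P(k)$ be the inner product of the images of $e_1\wedge\dots\wedge e_j$ and $e_1\wedge\dots\wedge e_{j-1}\wedge e_{j+1}$ under $xk$. It is the off-diagonal entry of $p_j$ times a product of diagonal entries of $p(xk)$. Hence $\ell(p_j)\gg e^{-C\ell(x)}|P(k)|$. Let $k$ send $e_j,e_{j+1}$ to $(e_1\pm e_n)/\sqrt2$ and the other $e_i$ to basis vectors, up to sign. This shows $\sup|P|\gg e^{-C\ell(x)}\ell(x)$. Since $P$ lies in a fixed finite-dimensional space of polynomial functions on a connected compact group, the Remez inequality gives $\int|P|^{-\theta}dk\ll\sup|P|^{-\theta}$ for some $\theta>0$. The lemma follows.
\end{proof}

Let $\Sigma\subseteq i\aaa^*$ be the union of $\{0\}$, $\partial\Omega$, and the intersections of $\overline\Omega$ with the root hyperplanes. (For Theorems \ref{thm:smooth} and \ref{thm:range} take $\Sigma=\{0\}$.) Its $u$-neighbourhood has volume $O(u)$ for $u\le1$. Given $t\ge1$ and $s\ge1/t$, call a $W$-invariant entire function $h$ \emph{$s$-admissible} if
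\begin{equation}\label{eq:adm}
h(\lambda)\ll_Ae^{s\|\Re\lambda\|}\big(1+s\dist(i\Im\lambda,t\Sigma)\big)^{-A}\quad\text{for all }A .
\end{equation}
Our estimates will depend on such $h$ only through the constants in \eqref{eq:adm}. By the Paley--Wiener theorem, $f_h=\int h(\lambda)\phi_{-\lambda}\,d\pl(\lambda)$ is supported in $\ell\le s$.

Let $r=\dim\aaa$. For each $v\mid\infty$ the density of $\pl$ is $\ll\|\lambda_v\|\,\|\lambda\|^{d-r-1}$. Moreover $\|\lambda_v\|(1+\|\lambda_v\|\ell)^{-\theta}\le(t+\|\lambda\|)(1+t\ell)^{-\theta}$. Applying Lemma~\ref{lem:sph} at the place where $\ell(x_v)$ is largest, we obtain
\begin{equation}\label{eq:fh}
\int|h|\,d\pl\ll t^{d-1}/s,\qquad f_h(x)\ll e^{Cs}s^{-1}t^{d-1}(1+t\ell(x))^{-\theta}.
\end{equation}
Since the $\phi_\lambda$ are unitary matrix coefficients, the left invariant derivatives of $f_h$ of order $j$ are $\ll_jt^{d+j}$.

Fix $\psi\in C_c^\infty(\zzz)$ of integral one, supported in the unit ball. Our test functions are
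\[
f^Y(x)=f_h(x_\infty)\psi(\Log x_\infty-Y)\tau(x_f),\qquad\bar f=\RR^{-1}\int f^Y\,dY,
\]
where $Y$ runs over a bounded fundamental domain for $\Lambda$. An automorphic representation $\pi$ of $A_G\backslash G(\A)$ with $\cpt_\infty K$-fixed vectors has a central character which defines a character of $\zzz/\Lambda$, because $\OO^\times\subseteq K$. So $\bar f$ acts on these vectors by $h(\lambda_\pi)\pi_f(\tau)$ if $\pi$ is trivial on $Z(F_\infty)$, and by zero otherwise. Moreover,
\begin{equation}\label{eq:central}
v_n\sum_{z\in Z(F)}\bar f(z)=z(\tau)V\int h\,d\pl .
\end{equation}

\section{Local orbital integrals}\label{sec:loc}
Let $\chi\in F_v[X]$ be monic of degree $m\le n$. Let $\mathsf C_\chi$ be the matrix of multiplication by $X$ on $F_v[X]/\chi$ in the basis $1,X,\dots,X^{m-1}$, and let $e$ be the first basis vector. For $\chi(0)\ne0$ and $\phi\ge0$ put
\[
Z_v(\chi,\phi)=\int_{y\in\GL_m(F_v),\ \|ye\|\le1}\phi(y\mathsf C_\chi y^{-1})\Big(\frac{|\det y|}{|\chi(0)|^{(m-1)/2}}\Big)^{1+\eta}dy .
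\]
Multiplying the roots of $\chi$ by $z$ has the same effect as replacing $\phi$ by $\phi(z\,\cdot)$. To see this, substitute $y\mapsto y\,{\rm diag}(1,z,\dots,z^{m-1})$.

\begin{lemma}\label{lem:fin}
Let $v$ be finite and $q=q_v$.
\begin{itemize}
\item[(i)] For every monic $\chi\in\OO_v[X]$ of degree $m$, the sum of $[L:\OO_v^m]^{-1-\eta}$ over the $\mathsf C_\chi$-stable lattices $L\supseteq\OO_v^m$ is $1+O(q^{-1-\eta})$. Hence $Z_v(\chi,\One_{z\cpt_v})\le1+O(q^{-1-\eta})$ for all $\chi$ and all scalars $z$.
\item[(ii)] If $\phi$ is bi-$\cpt_v$-invariant, then $Z_v(\chi,\phi)\ll\int\phi\,\Delta^{\eta/2}\,\Xi$. For $m\ge2$ the same bound holds for $Z_v(\chi,\omega_v^{1/2}\phi)$.
\end{itemize}
\end{lemma}
\begin{proof}
For a matrix $x$ and a column vector $a$ put $\kr(x,a)=\det(a,xa,\dots,x^{m-1}a)$. It is unchanged by $x\mapsto x+ab$ for a row vector $b$, and by $x\mapsto x+z$ for a scalar $z$.

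The characteristic polynomial of $\mathsf C_\chi+eb$ is a unimodular affine function of $b$. Hence $(y,b)\mapsto(y(\mathsf C_\chi+eb)y^{-1},ye)$ is an isomorphism onto $\{\kr\ne0\}$, defined over the polynomial ring over $\Z$ in the coefficients of $\chi$. Its Jacobian is a unit, and by equivariance it equals $\pm(\det y)^{1-m}$. Thus, for $\Psi\ge0$ and with $d^+x$ the additive measure,
\begin{equation}\label{eq:thick}
\iint\Psi(x,a)\,|\kr(x,a)|^{\eta-1}d^+x\,da\asymp\iint\Psi(y\mathsf C_\chi y^{-1}+yeb,\,ye)\,|\det y|^{1+\eta}\,db\,dy .
\end{equation}
Suppose that $\Psi$ is invariant under $(x,a)\mapsto(kxk^{-1},ka)$ for $k\in\cpt_v$. Use polar coordinates first for $a$, and then successively for the parts of the columns of $x$ below the diagonal. This reduces the left side to $a=c_0e$ and to Hessenberg matrices, that is, $x_{ij}=0$ for $i>j+1$. Put $c_j=x_{j+1,j}$. The Jacobian is $\asymp\prod|c_j|^{m-1-j}$, and $\kr=\prod c_j^{m-j}$. So the measure on the left of \eqref{eq:thick} becomes, up to a bounded factor,
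\begin{equation}\label{eq:hess}
\prod_{j=0}^{m-1}|c_j|^{(m-j)\eta-1}dc_j\prod_{i\le j}dx_{ij}.
\end{equation}
It gives mass $O(1)$ to the integral pairs, and mass $O(q^{-\eta})$ to those with $|\kr|<1$.

(i) Write $L=y^{-1}\OO_v^m$, so that $x=y\mathsf C_\chi y^{-1}$ and $a=ye$ are integral. If $L\ne\OO_v^m$, then $\mathbb F_q^m/\mathbb F_q[x]a$ is non-zero, and the eigenvalues of $x$ on it are roots of the reduction of $\chi$. This property survives $x\mapsto x+ab$ for integral $b$. By \eqref{eq:thick}, the terms with $L\ne\OO_v^m$ are therefore bounded by the mass of the integral pairs with this property. The translations $x\mapsto x+z$, $z\in\OO_v$, preserve the measure, and for a given pair at most $m$ residue classes of $z$ produce the property. So this mass is $\ll q^{-1}q^{-\eta}$.

(ii) In \eqref{eq:thick} restrict to $b=b_0y\mathsf C_\chi y^{-1}$, with $b_0$ integral and $1+b_0ye$ a unit. These $b$ have measure at least $|\chi(0)|/2$, and they multiply $y\mathsf C_\chi y^{-1}$ on the left by $1+yeb_0\in\cpt_v$. Therefore
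\[
Z_v(\chi,\phi)\ll\iint_{\|a\|\le1}\phi(x)\Big(\frac{|\kr(x,a)|}{|\det x|^{(m-1)/2}}\Big)^{\eta-1}\frac{d^+x\,da}{|\det x|^m}=\int\phi\,d\nu ,
\]
where $\nu$ is the measure on invertible Hessenberg matrices obtained from \eqref{eq:hess}. It satisfies $\nu(\cpt_v)\ll1$.

Right multiplication by $p\in P_0$ preserves the Hessenberg matrices. For $j<m$ it scales $c_j$ by $p_{jj}$, and the $j$th column has $j+1$ entries. So it multiplies $\nu$ by
\[
|\det p|^{-(\eta-1)(m-1)/2}\prod_{j<m}|p_{jj}|^{(j+1)-m+(m-j)\eta-1}=\delta_0(p)^{(\eta-1)/2}.
\]
Hence $\int\phi\,d\nu=\nu(\cpt_v)\int\phi(x)\delta_0(p(x))^{(\eta-1)/2}dx\ll\int\phi\,\Delta^{\eta/2}\Xi$.

For the last assertion we may take $\phi=\One_{\cpt_v}$, since $\omega_v=1$ outside $F_v^\times\cpt_v$. If $\omega_v(x)\ge q^j$, then $x\equiv z\bmod\varpi^j$ for a scalar $z$, and $mz\equiv\tr\mathsf C_\chi$ leaves $O(1)$ classes $z$. The lattice $L$ is then stable under $(\mathsf C_\chi-z)/\varpi^j$. It contains the lattice generated by $e$ under this matrix, in which $\OO_v^m$ has index $q^{jm(m-1)/2}\ge q^j$. By (i) such $L$ contribute $O(q^{-j})$, and $\sum_jq^{j/2}q^{-j}\ll1$.
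\end{proof}

\begin{lemma}\label{lem:arch}
For $v\mid\infty$ and $\varrho>0$ we have $Z_v(\chi,\One_{\ell<\varrho})\ll e^{C\varrho}\varrho^{[F_v:\R]m(m-1)/2}$.
\end{lemma}
\begin{proof}
Since $\det y=\kr(x,a)$, the bracket in the definition of $Z_v$ is $\ll e^{C\varrho}$. So we may take $\eta=0$. By Fatou's lemma we may assume that $\chi$ is separable. The centraliser $(F_v[X]/\chi)^\times$ of $\mathsf C_\chi$ then has an open dense orbit through $e$. Integrating over it first shows that $Z_v$ is a bounded multiple of the orbital integral of $\mathsf C_\chi$, normalised by the square root of the Weyl discriminant.

By Harish-Chandra descent this is a normalised orbital integral of the constant term along a parabolic subgroup $MU$. Here $M$ is a product of groups $\GL_1(F_v)$ and $\GL_2(\R)$, and the element is elliptic in $M$. The constant term is $\ll e^{C\varrho}\varrho^{\dim_\R U}$ and is supported in $\ell\le\varrho$.

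An elliptic element of $\GL_2(\R)$ of angle $\alpha$ moves a point of the hyperbolic plane at distance $u$ from its centre by $2\,{\rm arsinh}(|\sin\alpha|\sinh u)$. The disc of radius $u$ has area at most $2\pi\sinh u$, and the normalising factor is $2|\sin\alpha|$. So each such block contributes $\ll e^{C\varrho}\varrho$.
\end{proof}

\section{The contribution of a conjugacy class}\label{sec:class}
For $T\ge1$ let $X^T$ be the set of $x\in X$ such that $\deg E\le T\dim E\,(n-\dim E)$ for all subspaces $E\subseteq\mathcal V_x$.

\begin{proposition}\label{prop:class}
For every non-central conjugacy class $\ccc\subseteq G(F)$ and every $\varrho>0$,
\[
\int_{X^T}\sum_{\gamma\in\ccc}(\One_{\ell\le\varrho}\otimes\tau)(x^{-1}\gamma x)\,dx\ll\frac{v_n}{\vol K}\,e^{C\varrho}\Big(\frac{\varrho^{n_F}}D\Big)^{\frac12\dim\ccc}\frac{\deg\tau}{\Delta(g)^{1/2-\eps}}\,N^{-c\eps}(De^T)^\eta .
\]
\end{proposition}
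\begin{proof}
We may replace the test function by $f=\One_{\ell\le\varrho}\otimes\bar\tau$. Let $\chi_1,\dots,\chi_l$ be the invariant factors of $\ccc$, with $\chi_{i+1}\mid\chi_i$ and degrees $m_i$. Then $m_1\ge2$. Put
\[
n_i=m_i+\dots+m_l,\qquad\nu=n_2+\dots+n_l,\qquad\text{so that}\quad\tfrac12\dim\ccc=\tbinom n2-\nu .
\]
Let $P=MU$ be the standard parabolic subgroup of type $(m_i)$, let $\gamma_0=(\mathsf C_{\chi_i})_i\in M(F)$, and let $e_{(i)}$ be the first basis vector of the $i$th block.

\emph{Unfolding.} For $\gamma\in\ccc$ choose successively $a_i\in F^n/E_{i-1}$ with annihilator $\chi_i$, where $E_0=0$ and $E_i/E_{i-1}=F[\gamma]a_i$. A cyclic submodule generated by an element of maximal order is a direct summand. So the tuples $(\gamma,a_1,\dots,a_l)$ form a single $G(F)$-orbit. It contains $(\gamma_0,e_{(1)},\dots,e_{(l)})$, whose stabiliser is the centraliser $U_{\gamma_0}(F)$.

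At each step $a_i$ only has to avoid at most $n$ proper subspaces. Let $x\in X^T$ and $R=C(De^{nT})^{1/n_F}$. By (B3) the lattice of $\mathcal V_x/E_{i-1}$ is generated by vectors much shorter than $R$. A proper subspace misses one of the generators, and so contains only a small proportion of the lattice vectors of length at most $R$. The number of possible $a_i$ among these vectors is thus $\gg R^{n_Fn_i}D^{-n_i/2}e^{\deg(\mathcal V_x/E_{i-1})}$.

We insert the sum over the $a_i$, divided by these lower bounds, and unfold. We also replace $G(\A)^1$ by $\{1\le|\det x|\le2\}$ and write $x=umk$, $m=(x_1,\dots,x_l)$. This bounds our integral by
\begin{equation}\label{eq:unf}
D^{\dim U/2}\int\prod_{i=1}^l\frac{D^{n_i/2}}{R^{n_Fn_i}\,|\det x_i\cdots\det x_l|}\int_{\mathcal N(\A)}f(m^{-1}\gamma m)\,d\gamma\ \delta_P(m)^{-1}dm .
\end{equation}
Here $|\det m|\asymp1$, each $x_i^{-1}e$ is integral of length $\ll R$, and $\mathcal N\simeq U_{\gamma_0}\backslash U$ is the $U$-conjugacy class of $\gamma_0$ with its Tamagawa measure. By \eqref{eq:taubar} we may now replace $\bar\tau$ by $\tau_0$, at the cost of the factors displayed there. Among them only $\omega(x_1^{-1}\mathsf C_{\chi_1}x_1)^{1/2}$ is not constant, and it depends only on $m$.

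\emph{Enlarging the orbit.} An element of $\mathcal N$ has the form $\left(\begin{smallmatrix}\mathsf C_{\chi_1}&B\\0&\gamma'\end{smallmatrix}\right)$, where $\gamma'$ lies in the analogous orbit for $\chi_2,\dots,\chi_l$ and $B=\mathsf C_{\chi_1}B'-B'\gamma'$ for some $B'$. The rows $B_2,\dots,B_{m_1}$ can be prescribed freely: take the last row of $B'$ to be zero and solve upwards. Since $\chi_1(\gamma')=0$, the first row is then determined by $\sum_jB_j\gamma'^{\,j-1}=0$.

By induction $\mathcal N$ is an affine space. Its coordinates are the entries above the diagonal blocks which are not in the first row of a block. Let $U'$ consist of the matrices $u'=1+\sum_{i<l}e_{(i)}b_i$, where the row $b_i$ is supported in the blocks after the $i$th. Left multiplication by $u'$ changes only the other entries above the diagonal blocks, and does so bijectively. Thus multiplication $U'\times\mathcal N\to U\gamma_0$ is an isomorphism of affine spaces over $F$. Nowhere vanishing volume forms on an affine space are proportional, so it preserves Tamagawa measures.

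Restrict to those $u'$ for which every $b_im$ is integral and of length at most $\varrho/R$. They have measure
\[
\asymp\prod_{i=2}^l(\varrho/R)^{n_Fn_i}D^{-n_i/2}|\det x_i\cdots\det x_l|^{-1}.
\]
For these, $m^{-1}u'm$ lies in $\cpt_f$ at the finite places and has $\ell\ll\varrho$. So the inner integral in \eqref{eq:unf} is at most $\int_{U(\A)}f^+(m^{-1}u\gamma_0m)\,du$ divided by this measure, where $f^+=\One_{\ell<C\varrho}\otimes\tau_0$ and $du$ is the Tamagawa measure.

\emph{Factorisation.} The determinants and the powers of $R$ now cancel for $i\ge2$. The factor $D^{\dim U/2}\delta_P(m)^{-1}$ turns the last integral into the constant term $f^{+(P)}(m^{-1}\gamma_0m)$. Substitute $y_i=(CR)^{-1}x_i^{-1}$, with $CR\in A_G$. Then $\|y_ie\|_v\le1$ for all $v$, and
$R^{-n_Fn}\asymp R^{n_Fn\eta}\prod_i|\det y_i|^{1+\eta}$.
We drop the condition on $|\det m|$. By the product formula for the $\chi_i(0)$, we are left with
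\[
D^{n/2+\nu}\varrho^{-n_F\nu}R^{n_Fn\eta}\prod_vZ_v^M ,
\]
where $Z_v^M$ is the tensor product of the functionals $Z_v(\chi_i,\cdot)$ applied to $f_v^{+(P)}$. For $v\in S$ the first block carries the weight $\omega_v^{1/2}$.

At infinity the constant term is $\ll e^{C\varrho}\varrho^{n_F\dim U}$ and is supported where all blocks have $\ell\ll\varrho$. By Lemma~\ref{lem:arch} these places contribute $\ll e^{C\varrho}\varrho^{n_Fn(n-1)/2}$. The finite places $v\notin S$ with $\Delta(g_v)=1$ contribute $O(1)$ by Lemma~\ref{lem:fin}(i). At the remaining places we use Lemma~\ref{lem:fin}(ii) and $\int_M\tau_0^{(P)}\Xi^M=\int_G\tau_0\Xi=\Xi(g)$. By \eqref{eq:mac} they contribute $\ll N^\eta\Delta(g)^{-1/2+\eta}$. Since $n/2+\nu=(n^2-\dim\ccc)/2$, the proposition follows from \eqref{eq:vol}.
\end{proof}

If the minimal polynomial of $\ccc$ has degree $m\ge2$, then $\nu\le\binom{n-m+1}2$. Hence
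\begin{equation}\label{eq:dim}
\dim\ccc\ge(m-1)(2n-m)\ge2(n-1).
\end{equation}

\begin{lemma}\label{lem:count}
Let $Y\in\zzz$. Consider the classes in $G(F)$ which have an adelic conjugate $x$ with $\ell(x_\infty)\le\varrho$, $\|\Log x_\infty-Y\|\le1$ and $x_f\in KgK$. The number of those whose minimal polynomial has degree $m$ is
\[
\ll e^{C\varrho}\Delta(g)^\eta\min\{\Delta(g),\deg\tau\}^{(m-1)/(2n-2)}.
\]
\end{lemma}
\begin{proof}
It suffices to count the minimal polynomials $\chi_1=X^m+a_1X^{m-1}+\dots+a_m$. At a finite place the absolute values $|\alpha_1|_v\ge\dots\ge|\alpha_m|_v$ of the roots lie in $q_v^{\Z/n!}$, between $\|g_v^{-1}\|^{-1}$ and $\|g_v\|$. There are $\ll\Delta(g)^\eta$ possibilities for all of them together, and we fix one.

At the infinite places $Y$, $g$ and the product formula determine the $|\alpha_i|_v$ up to factors $e^{O(1+\varrho)}$. By (B2) and the product formula for $a_m$, there are $\ll e^{C\varrho}\prod_{v<\infty}|\alpha_1\cdots\alpha_j|_v|a_m|_v^{-j/m}$ choices for $a_j$. This leaves $\ll e^{C\varrho}\Delta(\chi_1)^{1/2}$ polynomials.

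For real numbers $u_i,u$ we have $\sum_{i<j\le m}|u_i-u_j|\le(m-1)\sum_{i\le m}|u_i-u|$. Apply this to logarithms of absolute values, with $u$ coming from each of the $n-m$ further roots of the characteristic polynomial $\chi$. It gives $\Delta(\chi_1)\le\Delta(\chi)^{(m-1)/(n-1)}$. Now use \eqref{eq:scale}.
\end{proof}

\section{Truncation and summary for the geometric side}\label{sec:geom}
Let $f\in C_c^\infty(G(\A)^1)$ and $x\in X$. For $E\subseteq\mathcal V_x$ put $\varphi(E)=\deg E-T\dim E\,(n-\dim E)$. Call a flag $\mathcal P$ of proper non-zero subspaces, possibly empty, \emph{positive} if $\varphi>0$ on its members. Arthur's modified kernel \cite{Ar78} at the point $2T\rho^\vee$ is
\[
k^T(x)=\sum_{\mathcal P\text{ positive}}(-1)^{|\mathcal P|}K_{\mathcal P}(x),\qquad K_{\mathcal P}(x)=\sum_{\gamma\in M(F)}\int_{U(\A)}f(x^{-1}\gamma ux)\,du,
\]
where $MU$ is the stabiliser of $\mathcal P$ and $du$ is the Tamagawa measure.

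For large $T$ the integral $J^T(f)=\int_Xk^T$ converges absolutely and is a polynomial of degree less than $n$. The same then holds for every $T$. Indeed, the identity of \cite[\S2]{Ar81} expresses $k^T$ pointwise through the modified kernels of the Levi subgroups at one fixed large parameter, multiplied by compactly supported functions with polynomial integrals. The distribution in the trace formula is $J(f)=J^0(f)$.

Let $Q\ge2D$. We say that $f$ has \emph{size $B$ and complexity $Q$} if the following hold.
\begin{itemize}
\item On its support $\|x_v\|\le r_v$ and $\|x_v^{-1}\|\le r_v'$, where $\prod r_v\le Q$ and $\prod r'_v\le Q$.
\item It is right $\Gamma(\nnn)$-invariant for a positive integer $\nnn\le Q$.
\item Its left invariant derivatives of order $j\ge0$ are $\ll_jBQ^j$.
\end{itemize}

\begin{lemma}\label{lem:tail}
For such $f$, if $T\ge C\log Q$ and $x\notin X^T$, then $k^T(x)\ll Be^{-T}$.
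\end{lemma}
\begin{proof}
By (B1) the function $\varphi$ is supermodular. Hence every pair $E'\subset E''$ has a canonical filtration \cite{Gr84}. This is the unique filtration for which the points $(\dim E,\varphi(E))$ in each step lie on or below the chord, and the slopes of the chords strictly decrease.

Refining all steps of a positive flag in this way gives a positive flag $\mathcal Q$, which is non-empty as $x\notin X^T$. The flags refined to a given $\mathcal Q$ are exactly those obtained by omitting some of the members at which the slope drops. The first slope of $\mathcal Q$ is positive and the last is negative. Choose a member $E$ where the drop is largest, and write this drop as $\beta-2T>0$. Then all slopes are $O(\beta)$. Adding or omitting $E$ pairs off the flags refined to $\mathcal Q$, with opposite signs.

A step of slope $\sigma$ from dimension $a$ to dimension $b$ has
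\[\mu_{\max}\le\sigma+T(n-2a-1),\qquad\mu_{\min}\ge\sigma+T(n-2b+1).\]
So every subquotient made of steps of $\mathcal Q$, including $\mathcal V_x$, has $\mu_{\max},\mu_{\min}=O(\beta)$. Let $\mathcal P$ and $\mathcal P'=\mathcal P\cup\{E\}$ be a pair, and let $E'\subset E\subset E''$ be the neighbours of $E$ in $\mathcal P'\cup\{0,F^n\}$. The slopes decrease between $E'$ and $E''$, whence
\begin{equation}\label{eq:gap}
\mu_{\min}(E/E')-\mu_{\max}(E''/E)\ge\beta .
\end{equation}

Let $P'=M'U'$ be the stabiliser of $\mathcal P'$, which we may assume to be standard. An element $\gamma$ contributing to $K_{\mathcal P}$ has norm at most $r_v$ on each graded piece. By (B2) and \eqref{eq:gap} it preserves $E/E'$. Poisson summation now gives
\[
K_{\mathcal P}(x)-K_{\mathcal P'}(x)=\sum_{\gamma\in M'(F)}\ \sum_{0\ne\xi\in\Hom(E/E',E''/E)}\ \int_{U'(\A)}f(x^{-1}\gamma ux)\psi_\xi(u)\,du,
\]
where $\psi_\xi$ is the standard character of $U'/U$ attached to $\xi$. By (B2) there are $\ll e^{C\beta}$ relevant $\gamma$.

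Write $x=pk$ with $p\in P'(\A)$, and conjugate $u$ by $p$, at the cost of a factor $e^{O(\beta)}$. The integral vanishes unless $\xi$ becomes integral after multiplication by $\nnn$ and the different. By (B2) and \eqref{eq:gap} such $\xi$ form a lattice whose non-zero vectors have length $|\xi|\gg(e^\beta Q^{-C})^{1/n_F}\gg Qe^{\beta/2n_F}$. Integration by parts bounds the integral by $O_j(Be^{C\beta}(Q/|\xi|)^j)$. Hence $K_{\mathcal P}-K_{\mathcal P'}\ll_ABe^{-A\beta}$ for every $A$.

Finally put $\mu=\mu_{\max}(\mathcal V_x)$. A subspace of positive degree has $\mu_{\min}\ge-n\mu$, so by (B3) it is spanned by lattice vectors of length $\ll(De^\mu)^C$. By (B2) there are thus $\ll(De^\mu)^C$ positive flags. Since always $\beta\gg T+\mu$, the lemma follows.
\end{proof}

\begin{cor}\label{cor:trunc}
With $T=C\log Q$ we have
\[
J(f)-v_n\sum_{z\in Z(F)}f(z)\ll\int_{X^{2T}}\sum_{\gamma\notin Z(F)}|f(x^{-1}\gamma x)|\,dx+v_nB/Q .
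\]
\end{cor}
\begin{proof}
On $X^T$ only the empty flag is positive. Unfolding the sum over the subspaces of dimension $m$ gives
\[\vol(X\smallsetminus X^T)\ll\sum_{0<m<n}v_mv_{n-m}D^{m(n-m)/2}e^{-T}\ll v_ne^{-T}.\]
Also $\sum_z|f(z)|\ll BQ$ by (B2). So by Lemma~\ref{lem:tail} the asserted bound holds with $J^{T'}(f)$ in place of $J(f)$, for all $T'\in[T,2T]$. The value at $0$ of a polynomial of degree less than $n$ is $\ll$ its supremum on $[T,2T]$.
\end{proof}

\begin{proposition}\label{prop:geom}
Let $h$ be $s$-admissible. Then
\begin{equation}\label{eq:geom}
J(\bar f)-z(\tau)V\int h\,d\pl\ll Vt^d\,e^{Cs}\Big(\frac{s^{n_F}}D\Big)^{n-1}\frac{(tD)^\eta}{(st)^{1+\theta}}\,N^{-c\eps}(\deg\tau)^{1+\eps}.
\end{equation}
\end{proposition}
\begin{proof}
Each $f^Y$ has size $t^d/\vol K$ and complexity $Q=(2tDNe^s\deg\tau)^C$. We take $C$ so large that the last term in Corollary~\ref{cor:trunc} is negligible. By \eqref{eq:fh},
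\[
f_h\ll e^{Cs}s^{-1}t^{d-1}\sum_\varrho(t\varrho)^{-\theta}\One_{\ell\le\varrho},
\]
with $\varrho$ running dyadically from $1/t$ to $2s$. Apply Proposition~\ref{prop:class} (with $\eps/2$), Lemma~\ref{lem:count} and \eqref{eq:dim}, and note that
\[\Delta(g)^{\eps'-1/2}\min\{\Delta(g),\deg\tau\}^{1/2}\le(\deg\tau)^{\eps'}\qquad(0<\eps'\le1/2).\]
The largest $\varrho$ dominates, and $Q^\eta$ is absorbed for small $\eta$. Thus $J(f^Y)-v_n\sum_zf^Y(z)$ is bounded by $\RR$ times the right side of \eqref{eq:geom}.

Every $\gamma$ contributing to some $K_{\mathcal P}$ has $\det\gamma\in\det g\cdot\hat\OO^\times$. So $\Log\gamma$ lies in a fixed coset of $\frac1n\Lambda$, and all terms vanish for $Y$ outside a subset of $\zzz/\Lambda$ of measure $O(1)$. Averaging over $Y$ therefore gains the factor $\RR^{-1}$. Now use \eqref{eq:central}.
\end{proof}

\section{The spectral side of the trace formula}\label{sec:spec}
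By \cite{FLM11}, $J(f)$ is the trace of $f$ on the discrete spectrum plus a linear combination of integrals
\begin{equation}\label{eq:spec}
\int_{i(\aaa_L^G)^*}\tr\big(\mathcal M(\lambda)\rho(P,\lambda,f)\big)\,d\lambda .
\end{equation}
The number of terms and the coefficients are bounded in terms of $n$. Here $P=MU$ is a proper standard parabolic subgroup, $L\supseteq M$ is a Levi subgroup, and $\rho(P,\lambda)$ is induced from the discrete spectrum of $M$. The operator $\mathcal M(\lambda)$ commutes with $\cpt$. It is a product of unitary intertwining operators and of $\dim\aaa_L^G$ logarithmic derivatives of rank one intertwining operators, evaluated at independent linear forms in $\lambda$.

Let $\Pi(M,t)$ be the set of discrete representations of $A_M\backslash M(\A)$ which are spherical at infinity, with archimedean parameter of norm at most $t$. By \cite{MoWa89} the discrete spectrum of $\GL_m$ is multiplicity free, and consists of the Speh representations attached to the cuspidal representations $\sigma$ of $\GL_a$ with $m=ab$.

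\begin{lemma}\label{lem:int}
Let $t\ge1$ and $\pi\in\Pi(M,t)$. On the $\cpt_\infty\Gamma(\nnn)$-fixed vectors of $\Ind\pi$ we have
\[\int_{\|\lambda\|\le t}\|\mathcal M(\lambda)\|\,d\lambda\ll t^{\dim\aaa_L^G}(tD\nnn)^\eta .\]
\end{lemma}
\begin{proof}
For fixed $F$ this is contained in \cite[\S5]{FLM15}, and we check the uniformity. It suffices to bound the integral of the norm of a rank one logarithmic derivative over a unit interval at height $O(t)$ by $O(\log2tD\nnn)$. Write the operator as $n(s)\otimes_vR_v(s)$. Here $n(s)$ is the usual quotient of completed Rankin--Selberg $L$-functions and their $\epsilon$-factor, and $R_v$ is the normalised local operator \cite{Ar89}. Both are unitary on $i\R$.

A local twist by a character of the determinant changes neither factor. After such a twist, a given $\cpt_v$-type trivial on $\Gamma(\nnn)$ is trivial on the full principal congruence subgroup of level $\nnn$. By \cite{BuHe97} the Rankin--Selberg conductors are therefore at most $(D\nnn)^C$.

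The function $n'/n$ is real on $i\R$. Up to the logarithm of the conductor, it is a signed sum of $O(1)$ terms $\Re\frac{\Lambda'}\Lambda(s+a,\sigma\times\tilde\sigma')$, with $\sigma,\sigma'$ cuspidal and $a$ real and bounded. In the Hadamard expansion, a zero or pole at vertical distance $u$ from the interval contributes $\ll(1+u^2)^{-1}$ to the integral. The sum of these quantities is $\ll\log2tD\nnn$, as one sees by evaluating the same expansion on $\Re s=3$. There the finite part of $\Lambda'/\Lambda$ is $O(1)$ by \cite{JaSh81}.

For $v\nmid\nnn$ the operator $R_v$ acts on the spherical vector by a constant, times an exponential coming from the different $\mathfrak d$. These places contribute $O(\log D)$. For $v\mid\nnn$ the matrix coefficients of $R_v$ are rational in $q_v^{-s}$ of degree $\ll{\rm ord}_v(\nnn\mathfrak d)$. This is the main theorem of \cite{FLM12}, whose constant depends only on $n$ and $[F_v:\Q_p]$, combined with the conductor bound. A rational matrix function which is unitary on the unit circle has total variation there at most $2\pi$ times its degree \cite[\S5]{FLM15}. So $v$ contributes $\ll{\rm ord}_v(\nnn\mathfrak d)\log q_v$.
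\end{proof}

If $M$ has type $(n_i)$, put $v_M=\prod v_{n_i}$ and $d_M=\dim A_M\backslash M(F_\infty)/\cpt_\infty^M$. By \eqref{eq:vol} and the Iwasawa decomposition,
\begin{equation}\label{eq:levi}
v_M\ll v_nD^{-\dim U+\eta},\qquad d_M+\dim\aaa_M^G=d+\dim\zzz-n_F\dim U .
\end{equation}

\begin{lemma}\label{lem:upper}
Let $\xi$ be an irreducible representation of $\cpt_f$ trivial on $\Gamma(\nnn)$. For $t\ge1$ and every standard $P=MU$, including $P=G$,
\[
\sum_{\pi\in\Pi(M,t)}[\Ind\pi_f:\xi]\ll v_Mt^{d_M}(tD\nnn)^\eta\dim\xi^{U(\hat\OO)}.
\]
\end{lemma}
\begin{proof}
We use induction on $n\ge1$. (The assumption $n_F(n-1)\ge2$ has not been used so far.) For $P\ne G$ apply Frobenius reciprocity, decompose $\xi^{U(\hat\OO)}$ under $M(\hat\OO)$, and use the induction hypothesis for each factor of $M$.

For $P=G$ take a smooth bi-$\cpt_\infty$-invariant bump function $f_0\ge0$ on $A_G\backslash G(F_\infty)$, of mass one and radius $c/t$. The spherical transform of $f_0*f_0^*$ is non-negative on the unitary spectrum, at least $1/4$ for parameters of norm at most $t$, and rapidly decreasing on the scale $t$. So the sum in question is $\ll$ the discrete trace of $f=(f_0*f_0^*)\otimes\overline{\tr\xi}$.

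The function $f$ has size $t^{d_G}\dim\xi$ and complexity $(2tD\nnn)^C$. Corollary~\ref{cor:trunc}, together with Proposition~\ref{prop:class} and Lemma~\ref{lem:count} for $K=\cpt_f$ and $g=1$, gives $J(f)\ll v_nt^{d_G}(tD\nnn)^\eta\dim\xi$. Here only $O(1)$ units contribute to the central terms, and for $n=1$ there are no other terms. The integrals \eqref{eq:spec} satisfy the same bound, by a dyadic decomposition, Lemma~\ref{lem:int}, the case $P\ne G$, and \eqref{eq:levi}.
\end{proof}

\begin{proposition}\label{prop:spec}
Let $h$ be $s$-admissible. Then
\[
J(\bar f)-\sum_{\pi\in\mathcal F_K}h(\lambda_\pi)\tr\pi_f(\tau)\ll Vt^de^{Cs}(t^{n_F}D)^{-(n-1)+\eta}N^{-c}\deg\tau .
\]
\end{proposition}
\begin{proof}
Only the subset $\Pi^0(M,t)$ of representations trivial on $Z(F_\infty)$ contributes. By Minkowski's theorem the torus $\zzz/\Lambda$ has $\gg\RR t^{\dim\zzz}$ characters of norm at most $t$. Extend each of them to an unramified Hecke character. The resulting twists of $\Pi^0(M,t)$ are disjoint subsets of $\Pi(M,Ct)$, and twisting does not change the restriction to $\cpt_f$. So for $\Pi^0(M,t)$ the bound of Lemma~\ref{lem:upper} may be divided by $\RR t^{\dim\zzz}$.

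Since $\sum_\xi\dim\xi^{U(\hat\OO)}\dim\xi^K=|U(\hat\OO)\backslash\cpt_f/K|$, we get from \eqref{eq:cusps} and \eqref{eq:levi}, for $P\ne G$,
\[
t^{\dim\aaa_M^G}\sum_{\pi\in\Pi^0(M,t)}\dim(\Ind\pi_f)^K\ll Vt^d(t^{n_F}D)^{-\dim U+\eta}N^{-c}.
\]
We have $\dim U\ge n-1$, the operator norm of $\tau$ is at most $\deg\tau$, and $h(\lambda)\ll_Ae^{Cs}(1+\|\lambda\|/t)^{-A}$ on the unitary spectrum. With Lemma~\ref{lem:int} this bounds \eqref{eq:spec}.

A residual representation of $G$ embeds, as a representation of $\cpt$, into $\Ind\sigma^{\otimes b}$ with $b\ge2$, and is determined by $\sigma$. So the same estimate covers the residual spectrum.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:smooth}(i)}\label{sec:main}
Since $n_F(n-1)\ge2>1+\theta$ and $st\ge1$, the bound of Proposition~\ref{prop:spec} is majorised by that of Proposition~\ref{prop:geom}. So for $s$-admissible $h$ the error $\EE(h,\tau)$ is bounded by the right side of \eqref{eq:geom}. The function $h_t$ is $s$-admissible with $s\asymp1/t$, and Theorem~\ref{thm:smooth}(i) follows.

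Now put $\mathcal T=tDN^\eps$ and $L=1+c_0\log\mathcal T$. If $c_0$ is small in terms of $n$ and $F_\infty$, the same bound gives
\begin{equation}\label{eq:key}
\EE(h,\tau)\ll Vt^{d-1}(\deg\tau)^{1+\eps}\mathcal T^{-c}\qquad\text{for $s$-admissible $h$ with $s\le CL$.}
\end{equation}

Fix a radial Paley--Wiener function $\phi$ of type $1$ with integral one over $i\aaa^*$, and put
\[h^{(s)}(\lambda)=s^r\int_{t\Omega}\phi(s(\lambda-\mu))\,d\mu .\]
The same integral over all of $i\aaa^*$ equals $1$ for every complex $\lambda$. Hence $h^{(s)}(\lambda)-\One_{t\Omega}(i\Im\lambda)$ satisfies \eqref{eq:adm}. Thus $h^{(s)}-h^{(s/2)}$ is $s$-admissible, and so is $h^{(s)}$ itself if $s\asymp1/t$. Summing \eqref{eq:key} over $O(\log2tL)$ dyadic values of $s$, we find that it holds for $h^{(L)}$ with a smaller $c$. Moreover $\int h^{(L)}d\pl=\pl(t\Omega)+O(t^{d-1}/L)$.

It remains to compare $h^{(L)}$ with $\One_{t\Omega}$ on the spectrum. By unitarity $-\bar\lambda_\pi\in W\lambda_\pi$. So if $\Re\lambda_\pi\ne0$, then $i\Im\lambda_\pi$ lies on a root hyperplane, and it belongs to $t\Sigma$ if it belongs to $t\Omega$. It follows that $h^{(L)}-\One_{t\Omega}$ satisfies \eqref{eq:adm} at every $\lambda_\pi$, with $s=L$ and certain constants $C_A$. We construct an admissible majorant by Tur\'an's power sum method.

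Let $\phi_1(\lambda)=\int u(H)e^{\lambda(H)}dH$, where $u\ge0$ is smooth, supported in $\|H\|\le3$, and positive on $\|H\|\le2$. Then $\Re\phi_1(\lambda)\gg e^{\|\Re\lambda\|}$ for $\|\Im\lambda\|\le1/3$. For $\mu\in i\aaa^*$ put
\[
p_j(\lambda,\mu)=\sum_{w\in W}\phi_1(w\lambda-\mu)^j,\qquad H_0(\lambda,\mu)=\sum_{j=1}^{|W|}p_j(\lambda,\mu)\overline{p_j(-\bar\lambda,\mu)} .
\]
Suppose $-\bar\lambda\in W\lambda$. Then $H_0=\sum|p_j|^2\ge0$. Newton's identities give $\max_j|p_j|^{1/j}\gg|\phi_1(\lambda-\mu)|$, so $H_0\gg e^{\|\Re\lambda\|}$ if moreover $\|i\Im\lambda-\mu\|\le1/3$. Let $\psi_1(y)=\inf_AC_A\max(1,y)^{-A}$, and
\[
H(\lambda)=L^r\int_{i\aaa^*}\psi_1\big(L\dist(\mu,t\Sigma)\big)H_0(L\lambda,L\mu)\,d\mu .
\]
Then $H$ is $CL$-admissible, and $|h^{(L)}-\One_{t\Omega}|\ll H$ at every $\lambda_\pi$. By the Cauchy--Schwarz inequality,
\[
\sum_\pi H(\lambda_\pi)|\tr\pi_f(\tau)|\le\Big(\sum_\pi H(\lambda_\pi)\dim\pi_f^K\Big)^{1/2}\Big(\sum_\pi H(\lambda_\pi)\tr\pi_f(\tau^**\tau)\Big)^{1/2}.
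\]
The function $\tau^**\tau$ has mass $(\deg\tau)^2$, and is a non-negative combination of double cosets of degree at most $(\deg\tau)^2$. The only one of them meeting $Z(F)$ is $K$, which has coefficient $\deg\tau$. By \eqref{eq:fh} and \eqref{eq:key} the two sums on the right are
\[
\ll Vt^{d-1}/L\qquad\text{and}\qquad\ll Vt^{d-1}\big(\deg\tau/L+(\deg\tau)^{2+2\eps}\mathcal T^{-c}\big).
\]
Since $L\gg\log(2tDN)$, Theorem~\ref{thm:main} follows.\qed

\section{Proof of Theorem \ref{thm:smooth}(ii)}\label{sec:sharp}
Fix a prime $p$, large in terms of $h$. Let $w\mid p$ and $q=q_w$, and let $\chi$ be the character of a cuspidal representation of $\PGL_n(\mathbb F_q)$. Let $K$ be the kernel of $\cpt_f\to\PGL_n(\mathbb F_q)$, and let $\tau$ now be the inflation of $\chi$, extended by zero. It is a bounded combination of $O(1)$ Hecke operators of degree one, so it suffices to bound $\EE(h_t,\tau)$ from below.

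Since $\tau_w$ is a cusp form, $K_{\mathcal P}=0$ for $\mathcal P\ne\emptyset$, and $J(\bar f)$ is the cuspidal trace. Let $T=C\log2tD$ with $C$ large, and let $\mathcal Y\subseteq X$ be the set where all lines and hyperplanes have degree at most $T$. Then $X^{T/n}\subseteq\mathcal Y\subseteq X^{CT}$, the second inclusion by Minkowski's theorem. By Lemma~\ref{lem:tail}, $J(f^Y)$ is the integral of $\sum_\gamma f^Y(x^{-1}\gamma x)$ over $\mathcal Y$, up to a negligible error.

After averaging over $Y$, the central elements give the main term, again up to a negligible error. As in Proposition~\ref{prop:geom}, the classes of dimension at least $2n$ contribute $\ll Vt^d(t^{n_F}D)^{-n+\eta}$. The remaining classes have invariant factors of degrees $2,1,\dots,1$, and eigenvalues $a,b,\dots,b\in\OO^\times$. If $a\ne b$, the norm of $a/b-1$ is a bounded non-zero integer, so $a\not\equiv b$ modulo $w$. A cuspidal character vanishes on such elements. We are left with the unit multiples of transvections. They contribute $w_F\Theta/\RR$, where
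\[
\Theta=\int_{P(F)\backslash G(\A)^1}\One_{\mathcal Y}(x)\sum_{\xi\in F^\times}\Phi(\xi a_n/a_1)\,dx,\qquad\Phi(b)=(f_{h_t}\otimes\tau)(1+bE_{1n}).
\]
Here $P=MU$ is the stabiliser of the standard flag $E_1\subset E_{n-1}$, and $x=u\,{\rm diag}(a_1,m',a_n)k$.

We claim that $\One_{\mathcal Y}$ may be replaced by the two conditions $\deg E_1\le T$ and $\deg E_{n-1}\le T$. Fix such $a_1,a_n$ and average over $u$ and $m'$. A line of degree greater than $T$ contains a lattice vector outside $E_1$ of length at most $\varrho$, where $\varrho^{n_F}\asymp D^{1/2}e^{-T}$. Count these vectors by their images in $\mathcal V_x/E_{n-1}$ or in $E_{n-1}/E_1$. For the images use (B2) or Siegel's mean value theorem, and for the lifts use the average over $u$. Their mean number is
\[\ll\varrho^{n_Fn}+\varrho^{n_F(n-1)}e^{\deg E_{n-1}}\ll D^ne^{-T},\]
because $n\ge3$. The same holds for hyperplanes by duality. This proves the claim, up to a negligible error.

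Put $b=\xi a_n/a_1$. Then $\log|b|=-\deg E_1-\deg E_{n-1}$ and $\delta_P^{-1}=|b|^{n-1}$. Up to a negligible error and a positive constant factor, $\Theta$ therefore equals
\[
v_1v_{n-2}D^{n-3/2}\int_{\A^\times}\Phi(b)|b|^{n-1}\max\{0,2T+\log|b|\}\,d^\times b .
\]
Replacing the maximum by $2T+\log|b|$ changes it by at most $e^{-T}|b|^{-1/2}$, which is negligible as $n-3/2>1$. The integral then becomes $2T\mathcal Z(n-1)+\mathcal Z'(n-1)$, where $\mathcal Z(s)=\int\Phi(b)|b|^sd^\times b=\mathcal Z_\infty(s)\mathcal Z_w(s)\zeta_F^{(w)}(s)$ is Tate's integral. If $u_0\in\PGL_n(\mathbb F_q)$ is a transvection, then
\[
\mathcal Z_w(s)=\chi(u_0)+\frac{\chi(1)}{q^s-1}.
\]
Cuspidality gives $\chi(1)+(q^{n-1}-1)\chi(u_0)=0$. So $\mathcal Z_w$ has a simple zero at $n-1$, and $-\mathcal Z_w'(n-1)\asymp1$.

By polar coordinates, $\mathcal Z_\infty(n-1)$ is a positive multiple of the value at $1$ of the constant term of $f_{h_t}$ along the parabolic subgroup of type $(1,n-1)$. This is the integral of $h_t$ against the Plancherel measure of its Levi subgroup, which is $\asymp t^{d-n_F(n-1)}$. By \eqref{eq:vol} we conclude that
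\[
-w_F\Theta/\RR\asymp\kappa_FVt^d(t^{n_F}D)^{-(n-1)}.
\]
For large $tD$ this dominates all other errors.\qed

\section{Proof of Theorem \ref{thm:range} and of the corollaries}\label{sec:range}
Let $K=\cpt_f$, $t=1$ and $\deg\tau\le D^{n^2-1-\eps}$. Put $\vartheta=\Delta(g)/D^{n^2-1}\le D^{-\eps}$. We go through the terms of the trace formula once more. All bounds below are relative to $V(\deg\tau)^{1/2}D^\eta$.

\subsection{The geometric side}
By Proposition~\ref{prop:class} a class $\ccc$ contributes $\ll D^{-\dim\ccc/2}$. Let its minimal polynomial have degree $m$. If $2\le m\le n-1$, then $\dim\ccc\ge(m-1)(n+1)$ by \eqref{eq:dim}. By Lemma~\ref{lem:count} these classes contribute $\ll\vartheta^{(m-1)/(2n-2)}$ in total.

For $m=n$ put $B_j=\prod_{v<\infty}\|{\wedge^j}g_v\|\,|\det g_v|^{-j/n}$, so that $\prod_jB_j=\Delta(g)^{1/2}$. For fixed $Y$ the determinant takes $O(1)$ values. The $j$th coefficient of the characteristic polynomial satisfies $|a_j|_v\le r_v$ with $\prod_vr_v\ll B_j$. By (B3) in dimension one there are $\ll\max(B_j,D)D^{-1/2}$ such $a_j$. So the regular classes contribute
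\[
\ll D^{-(n^2-1)/2}\prod_{j=1}^{n-1}\max(B_j,D).
\]
If $B_j\ge D$ for $0<j<n$, this is $\vartheta^{1/2}$. Otherwise note that $\log B_j$ is concave in $j$ and vanishes at $0$ and $n$. By symmetry we may then assume $B_1<D$. This gives $B_j\le D^j$, and hence the bound $D^{-(n-1)/2}$.

\subsection{The spectral side}
Every non-cuspidal term is induced from Speh representations of types $(a_i,b_i)$, with $\sum a_ib_i=n$ and
\[
\alpha:=\frac{n^2-\sum a_i^2}{n^2-1}>0 .
\]
Apply Lemma~\ref{lem:upper} to the groups $\GL_{a_i}$, and twist as in Proposition~\ref{prop:spec}. The number of unramified data of this type which are trivial on $Z(F_\infty)$ and have parameter of norm at most $u\ge1$ is $\ll u^CVD^{-\alpha(n^2-1)/2+\eta}$.

Suppose that the real parts of the Satake exponents lie, at every finite place, in $\beta$ times the convex hull of the Weyl orbit of $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$. Then the spherical function is at most $\Delta^{\beta/2}\Xi$, so the eigenvalue of $\tau$ is
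\begin{equation}\label{eq:ev}
\ll\Delta(g)^{(1+\beta)/2+\eta}.
\end{equation}
We show that one can take $\beta\le\alpha$. By Lemma~\ref{lem:int} these terms then contribute $\ll\vartheta^{\alpha/2}$, which proves Theorem~\ref{thm:range}.

By \cite{JaSh81} and unitarity, the non-zero real exponents of a cuspidal representation come in pairs $\pm\sigma$ with $\sigma<1/2$. By convexity we may assume that there are $\lfloor a_i/2\rfloor$ pairs, all with $\sigma=1/2$. The exponents then form centred segments of lengths $m_l$. Each pair gives segments of lengths $b_i+1$ and $b_i-1$, and an odd $a_i$ gives one more of length $b_i$. Let $m=\max m_l$. The sum of the $j$ largest exponents is $\frac12\sum j_l(m_l-j_l)$ for some $j_l$ with $\sum j_l=j$. By the concavity of $x(1-x)$ this is at most $\frac mn\cdot\frac12j(n-j)$. So we can always take $\beta=m/n$. Let $b=\max b_i$.
\begin{itemize}
\item Let $b\ge2$ and $m=b+1$. Then $n\ge2b$ and $\sum a_i\le n-b$. So $n^2-\sum a_i^2\ge b(2n-b)\ge mn$.
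\item Let $b\ge2$ and $m=b$. Then $n^2-\sum a_i^2\ge b(2n-b)-1$, which is at least $mn$ if $b<n$. If $b=n$, then $\alpha=1$.
\item Let $b=1$, with all $a_i$ even. Then $n\ge4$, and $n^2-\sum a_i^2\ge4(n-2)\ge mn$.
\item Let $b=1$, with some $a_i$ odd. At most $(n-1)/2$ exponents are positive, and they equal $1/2$. So we can take $\beta=2/(n+1)$. This is at most $\alpha$, since $n^2-\sum a_i^2\ge2(n-1)$.\qed
\end{itemize}

\subsection{The corollaries}
The coefficient $a_\pi(\mathfrak b)$ is $\mathbb N(\mathfrak b)^{-(n-1)/2}$ times the sum of the eigenvalues of $\ll\mathbb N(\mathfrak b)^\eta$ double cosets, each of degree $\ll\mathbb N(\mathfrak b)^{n-1+\eta}$. This gives the first formula of Corollary~\ref{cor:coeff}. For the second, write $\tau^**\tau=\sum c_i\tau_i$ with $c_i\ge0$, and apply Theorem~\ref{thm:range} to each $\tau_i$. By \eqref{eq:mac},
\[
\sum_ic_i(\deg\tau_i)^{1/2}\le\int(\tau^**\tau)\,\Xi=\Big(\int\tau\,\Xi\Big)^2\ll(\deg\tau)^{1+\eta}.
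\]

In the situation of Corollary~\ref{cor:unr}, the bounds of \cite{LRS99} and \eqref{eq:ev} give $\tr\pi_f(\tau)\ll(\deg\tau)^{1-c}\dim\pi_f^K$. By Theorem~\ref{thm:main} the sum of $\dim\pi_f^K$ over $\lambda_\pi\in t\Omega$ is $\ll Vt^d$. This suffices if $(\deg\tau)^c\ge t\log(2tDN)$. Otherwise apply Theorem~\ref{thm:main} with $\eps=c\delta/2$.\qed

\end{document}
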